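\documentclass{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Positivity of $T$-systems and the thermodynamic Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the thermodynamic Bethe ansatz gives the free energy of the integrable spin chain of any Kirillov-Reshetikhin module over the Yangian of any simple Lie algebra, at every temperature and in every external field. The simplest case is the Gaudin-Takahashi solution of the Heisenberg chain. The proof replaces the string hypothesis by a positivity property of fused transfer matrices. As an application, we show that at low temperature the chains of level $k$ have the free energy of the level $k$ WZW model. Its central charge arises from the positive solution of the level $k$ restricted $Q$-system.
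\end{abstract}
\maketitle

\section{Introduction}
Fix a complex simple Lie algebra $\g$ of rank $r$ with dual Coxeter number $h^\vee$, and a positive integer $k$. Kirillov \cite{Ki} proposed to write the central charge
$$c=\frac{k\dim\g}{k+h^\vee}$$
of the level $k$ WZW model as a sum of dilogarithms, with arguments taken from a positive solution of the level $k$ restricted $Q$-system. His identity is now known in all types \cite{Ki,Nk,IIKKN}. Lee \cite{Lee} proved, for the classical types, that the positive solution consists of the quantum dimensions of the Kirillov-Reshetikhin (KR) modules in the WZW fusion ring. Behind both results lies a prediction of statistical mechanics which they do not prove. Every KR module defines an integrable spin chain, the thermodynamic Bethe ansatz (TBA) predicts its free energy, and the dilogarithm sum is what this prediction becomes at low temperature.

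Yang and Yang \cite{YY} introduced the TBA for the repulsive Bose gas, where it was later justified in \cite{DLP}. Gaudin \cite{Ga} and Takahashi \cite{Ta} adapted it to the Heisenberg chain in 1971, and it was extended to higher spin \cite{Ba} and to general $\g$ \cite{OW,BR,Ku}. For spin chains the derivation assumes the string hypothesis on Bethe roots, which is known to have exceptions \cite{EKS}. A second derivation \cite{Kl,JKS,KSS} applies the $T$-system to the quantum transfer matrix of \cite{Su}. It assumes instead, on numerical evidence, that the leading eigenvalues have no zeros in certain strips; see \cite[Sections 14 and 15]{KNS}. The closest rigorous results that we know concern the spin $1/2$ XXZ chain. G\"ohmann, Goomanee, Kozlowski and Suzuki \cite{GGKS} justified the quantum transfer matrix method at sufficiently high temperature. Its integral equations at low temperature are analysed in \cite{FGK}, and the ground state in \cite{Ko}. To our knowledge, the TBA had not been proved at all temperatures even for the Heisenberg chain.

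Here we prove it for every $\g$ and every KR module $V=W^{(p)}_s$ over the Yangian. The notation is explained in Section \ref{sec:back}. Let $\check R(u)$ be the normalized $R$-matrix on $V\otimes V$ and put
\begin{equation}\label{eq:P}
\mathsf h=i\check R'(0),\qquad
\cP(\beta,\mu)=\lim_{L\to\infty}\frac1L\log\tr_{V^{\otimes L}}\Big(e^{-\beta\sum_{j=1}^{L-1}\mathsf h_{j,j+1}}(e^\mu)^{\otimes L}\Big)
\end{equation}
for $\beta\in\R$ and $\mu\in\mathfrak h_\R$. The free energy is $-\cP/\beta$. Positive $\beta$ gives the antiferromagnet and negative $\beta$ the ferromagnet. Theorem \ref{thm:TBA} states that, for $\mu$ in the open dominant chamber, the TBA equations
\begin{equation}\label{eq:TBA}
\log\big(1+1/Y^{(a)}_m\big)=m(\alpha_a|\mu)-\beta E^{(a)}_m+\sum_{(b,n)\in H}\cM_{am,bn}*\log\big(1+Y^{(b)}_n\big)
\end{equation}
have a unique positive solution decaying in $m$, and that
\begin{equation}\label{eq:free}
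\cP(\beta,\mu)=s(\omega_p|\mu)+\frac1{2\pi}\sum_{m\ge1}\int_\R E^{(p)}_m\log\big(1+Y^{(p)}_m\big)\,dx .
\end{equation}
The functions $E^{(a)}_m$ and the kernels $\cM_{am,bn}$ are the usual ones, given in \eqref{eq:kernels}. Theorem \ref{thm:local} gives a form of this result which also holds on the walls of the chamber, and so at $\mu=0$. For $s=t_pk$ we then prove in Theorem \ref{thm:WZW} that
\begin{equation}\label{eq:WZW}
\cP(\beta,\mu)=-\beta e_0+\frac1{\beta v}\Big(\frac{\pi c}{6}+\frac{k(\mu|\mu)}{2\pi}\Big)+o(\beta^{-1})\qquad(\beta\to+\infty),
\end{equation}
with $v=\pi/h^\vee$ and an explicit ground state energy $e_0$. The second term is that of the level $k$ WZW model with velocity $v$, as predicted for $\mathfrak{sl}_2$ by Affleck \cite{Af}.

The main step is to prove the assumption on zeros (Theorem \ref{thm:zero}). KR modules are unitary, and this makes all fused quantum transfer matrices positive maps of one matrix algebra. They therefore share a Perron-Frobenius eigenvector. The $T$-system then shows that the eigenvalues cannot vanish on the boundary of the strip, so no zero can enter it as the temperature is lowered from infinity. The positive maps are transfer operators of the kind used for matrix product states \cite{FNW,EH}. No Bethe roots are needed.

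The paper is arranged as follows. Section \ref{background} collects known results on KR modules, $R$-matrices and $Q$-systems. In Section \ref{sec:pos} we prove the positivity and the absence of zeros, and relate the leading eigenvalue to $\cP$. In Section \ref{sec:TBA} we derive the TBA equations. In Section \ref{sec:low} we study low temperature, where the level $k$ restricted $Q$-system appears. Two computations are placed in the appendices.

\section{Notation and background}\label{sec:back}\label{background}
\subsection{Notation}
We keep the following notation.
\begin{itemize}
\item $\alpha_a,\omega_a$ ($a\in I=\{1,\dots,r\}$) are the simple roots and fundamental weights.
\item $(\cdot|\cdot)$ is the invariant form for which long roots have square length $2$, and $\Omega\in\g\otimes\g$ is its Casimir tensor.
\item $\mathfrak h_\R$ is the real span of the coroots, identified with its dual by $(\cdot|\cdot)$.
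\item $d_a=1/t_a=(\alpha_a|\alpha_a)/2$ and $C_{ab}=t_a(\alpha_a|\alpha_b)$. We write $b\sim a$ if $C_{ab}<0$.
\item $H=\{(a,m):a\in I,\ m\ge1\}$ and $[n]=\{n-1,n-3,\dots,1-n\}$, with $[0]=\emptyset$.
\item $\nu_{am,bn}=\max(0,|C_{ab}|-|C_{ba}m-C_{ab}n|)$ if $b\sim a$, and $\nu_{am,bn}=0$ otherwise.
\item $\hat f(\kappa)=\int f(x)e^{i\kappa x}dx$, and $\Gamma(\ell,\ell')=e^{-|\ell-\ell'|\kappa}-e^{-(\ell+\ell')\kappa}$ for $\kappa>0$.
\end{itemize}
Let $b\sim a$. If $t_a\le t_b$, then $\nu_{am,bn}$ is $1$ for $nd_b=md_a$ and $0$ otherwise. If $t_a>t_b=1$ and $m=t_aj+l$ with $0\le l<t_a$, it is $t_a-l$ for $n=j$, it is $l$ for $n=j+1$, and it is $0$ otherwise. Hence
\begin{equation}\label{eq:nu}
\sum_{n\ge1}\nu_{am,bn}\le|C_{ab}|,\qquad \sum_{n\ge1}n\,\nu_{am,bn}=|C_{ba}|m,\qquad |j|d_a<d_b\ \text{ for } j\in[\nu_{am,bn}].
\end{equation}
Moreover $\nu_{am,bn}$ is unchanged by $(m,n)\mapsto(m+t_a,n+t_b)$.

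We fix $(p,s)\in H$.The even functions $E^{(a)}_m$ and the even measures $\cM_{am,bn}=\cM_{bn,am}$ are defined by
\begin{equation}\label{eq:kernels}
\hat E^{(a)}_m=\delta_{ap}\frac{\pi\,\Gamma(md_p,sd_p)}{\sinh d_p\kappa},\qquad
\hat\cM_{am,bn}=\frac{\sinh((\alpha_a|\alpha_b)\kappa)\,\Gamma(md_a,nd_b)}{2\sinh d_a\kappa\,\sinh d_b\kappa}
\end{equation}
for $\kappa>0$. Thus $E^{(p)}_m(x)=\sum_{\ell\in I_m}2\ell/(x^2+\ell^2)$, where
$$I_m=d_p\cdot\{|m-s|+1,\,|m-s|+3,\dots,m+s-1\}.$$

\subsection{Yangians and KR modules}
We follow \cite[Chapter 12]{CP}, with deformation parameter $\hbar=2i$. The Yangian $\mathcal Y$ is generated by elements $x$ and $J(x)$ for $x\in\g$, and
$$\Delta J(x)=J(x)\otimes1+1\otimes J(x)+i[x\otimes1,\Omega].$$
All modules are finite-dimensional. The pull-back of $X$ by $J(x)\mapsto J(x)+ux$ is denoted by $X(u)$.

The simple modules $L(\mathbf m)$ are classified by their highest $\ell$-weights $\mathbf m$, which are monomials with non-negative exponents in variables $y_{a,u}$ ($a\in I$, $u\in\C$). Here $L(y_{a,u})$ is the fundamental module of highest weight $\omega_a$ on whose highest vector $J(h)$ acts by $u\,\omega_a(h)$. In terms of Drinfeld's Cartan currents $\xi_b(z)$, the symbol $y_{a,u}$ stands for the eigenvalues $\big(\frac{z-z_0-u+id_a}{z-z_0-u-id_a}\big)^{\delta_{ab}}$, with a constant $z_0$ independent of $a$. Put
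$$\mathsf a_{a,u}=y_{a,u+id_a}y_{a,u-id_a}\prod_{b\sim a}\prod_{j\in[|C_{ba}|]}y_{b,u+ijd_b}^{-1},\qquad
W^{(a)}_m=L\Big(\prod_{j\in[m]}y_{a,ijd_a}\Big).$$
Let $Q^{(a)}_m$ be the $\g$-character of the KR module $W^{(a)}_m$, so that $Q^{(a)}_0=1$. Its value at $e^\mu$ is written $Q^{(a)}_m(\mu)$. The weight spaces $m\omega_a-j\alpha_a$ of $W^{(a)}_m$ form one irreducible module over the $\mathfrak{sl}_2$ at the vertex $a$.

The Grothendieck ring is commutative. Modulo terms which lower the weight in the first factor, the currents satisfy
\begin{equation}\label{eq:tri}
\Delta\xi_a(z)\equiv\xi_a(z)\otimes\xi_a(z),\qquad \Delta x_a^+(z)\equiv x_a^+(z)\otimes1+\xi_a(z)\otimes x_a^+(z).
\end{equation}
For these two facts see \cite{Kn,CP}.

\begin{theorem}\label{thm:known}
Let $(a,m)\in H$.
\begin{enumerate}
\item The module $W^{(a)}_m(id_a)\otimes W^{(a)}_m(-id_a)$ has exactly two composition factors,
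$$W^{(a)}_{m-1}\otimes W^{(a)}_{m+1}\quad\text{and}\quad X^{(a)}_m=\bigotimes_{(b,n)\in H}\ \bigotimes_{j\in[\nu_{am,bn}]}W^{(b)}_n(ijd_a).$$
The highest $\ell$-weight of the second is that of the first times $\prod_{j\in[m]}\mathsf a_{a,ijd_a}^{-1}$.
\item Every $\ell$-weight of $W^{(a)}_m$ other than the highest is the product of the highest one, $\mathsf a_{a,imd_a}^{-1}$, and a monomial in the $\mathsf a_{b,u}^{-1}$.
\item $e^{-m\omega_a}Q^{(a)}_m$ converges coefficientwise as $m\to\infty$.
\item $\dim W^{(a)}_m$ is bounded by a polynomial in $m$.
\end{enumerate}
\end{theorem}
Parts (i)--(iii) are due to Nakajima \cite{Nj} and Hernandez \cite{He}, and the dimension in (iv) is a quasipolynomial by \cite{Lee2}. These papers treat quantum affine algebras. The statements only involve $q$-characters of simple modules, so they hold for $\mathcal Y$ by \cite{GT}.

\subsection{$R$-matrices}
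Drinfeld's universal $R$-matrix \cite{Dr,GTW} is a series $\mathcal R(u)\in1+u^{-1}(\mathcal Y\otimes\mathcal Y)[[u^{-1}]]$. It satisfies $(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23}$ and $(1\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}$, and it acts on $X(z)\otimes X'(z')$ as $\mathcal R(u+z-z')$ acts on $X\otimes X'$.

Let $X,X'$ be tensor products of simple modules, with highest $\ell$-weights $\mathbf m,\mathbf m'$. Then $\mathcal R(u)$ acts on the highest vector of $X\otimes X'$ by a scalar $\gamma(\mathbf m,\mathbf m';u)$, which is multiplicative in $\mathbf m$ and in $\mathbf m'$. The \emph{normalized $R$-matrix} $R_{X,X'}(u)=\gamma^{-1}\mathcal R(u)$ is rational in $u$ and equals $1$ at $u=\infty$. Followed by the flip $\mathsf P$, it gives a homomorphism
$$\check R_{X,X'}(u):X(u)\otimes X'\to X'\otimes X(u).$$
We put $V=W^{(p)}_s$ and $\check R=\check R_{V,V}$.

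\begin{lemma}\label{lem:scalar}
Let $X=W^{(a)}_m(id_a)\otimes W^{(a)}_m(-id_a)$. On the first composition factor of $X$, the operator $R_{V,X}(u)$ induces the normalized $R$-matrix. On the second it induces the normalized $R$-matrix times $\prod_{\ell\in I_m}\big(\frac{u-i\ell}{u+i\ell}\big)^{\delta_{ap}}$.
\end{lemma}
This standard computation is carried out in Appendix \ref{app:scalar}.

\subsection{$Q$-systems and the dilogarithm identity}
Theorem \ref{thm:known} (i) implies the $Q$-system
\begin{equation}\label{eq:Q}
\big(Q^{(a)}_m\big)^2=Q^{(a)}_{m-1}Q^{(a)}_{m+1}+\prod_{(b,n)\in H}\big(Q^{(b)}_n\big)^{\nu_{am,bn}}.
\end{equation}
Let $\cD^{(a)}_m$, $0\le m\le t_ak$, be positive numbers with $\cD^{(a)}_0=\cD^{(a)}_{t_ak}=1$ which satisfy \eqref{eq:Q} for $0<m<t_ak$. They exist by Brouwer's theorem, since the square root of the right side of \eqref{eq:Q} preserves the box $1\le\cD^{(a)}_m\le\dim W^{(a)}_m$. Their uniqueness will follow from Lemma \ref{lem:plateau}. Put
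$$f^{(a)}_m=1-\cD^{(a)}_{m-1}\cD^{(a)}_{m+1}\big/\big(\cD^{(a)}_m\big)^2 .$$
Let $\mathrm L(x)=-\frac12\int_0^x\big(\frac{\log(1-y)}y+\frac{\log y}{1-y}\big)dy$ be the Rogers dilogarithm, so that $\mathrm L(1)=\pi^2/6$.

\begin{theorem}[\cite{Ki,Nk,IIKKN}]\label{thm:dilog}
$\displaystyle\sum_{a\in I}\sum_{m=1}^{t_ak-1}\mathrm L\big(f^{(a)}_m\big)=\frac{\pi^2}6(c-r)$.
\end{theorem}
The references state this for $k\ge2$, in terms of the positive solution $f/(1-f)$ of the constant $Y$-system; see \cite[Sections 5 and 14]{KNS}. For $k=1$ only the short simple roots occur, and the statement is the identity of level $\max_a t_a$ for the diagram of type $A$ which they form.

\section{Positivity of $T$-systems}\label{sec:pos}
\subsection{Unitarity of KR modules}
Put $x^*=-x$ and $J(x)^*=-J(x)$ for $x$ in the compact form of $\g$. For such elements, each defining relation of $\mathcal Y$ equates a real Lie polynomial in the generators with $\hbar^2=-4$ times a real combination of symmetrized triple products. Hence $*$ extends to an antilinear anti-involution of $\mathcal Y$. It commutes with $\Delta$, because $\hbar$ is imaginary.

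Let $X^\dagger$ be the antilinear dual of $X$, made a module by $*$. Then $(X\otimes X')^\dagger=X^\dagger\otimes X'^\dagger$ and $X(u)^\dagger=X^\dagger(\bar u)$. The action of $J(h)$ on highest vectors shows that $L(y_{a,u})^\dagger\cong L(y_{a,\bar u})$. Taking subquotients of tensor products, we see that $\dagger$ conjugates the parameters of any highest $\ell$-weight. In particular $W^{(a)}_m(u)^\dagger\cong W^{(a)}_m(\bar u)$. So $W^{(a)}_m$ has a unique invariant Hermitian form for which the highest vector has norm $1$.

The next lemma is a form of Chari's cyclicity criterion \cite{Ch}. We prove it with the right-negative monomials of \cite{FM}.

\begin{lemma}\label{lem:simple}
Let $W=W^{(a)}_m$, $W'=W^{(b)}_n$ and $|\im u|<d_a+d_b$. Then $W'(u)\otimes W$ is simple, and $R_{W',W}$ is regular and invertible at $u$. Moreover $\check R_{W,W}(0)=1$.
\end{lemma}
\begin{proof}
Simplicity does not depend on the order of the factors or on a common shift. To prove it we may therefore assume $nd_b\le md_a$.

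Let $w\in W'(u)\otimes W$ be an eigenvector of all $\xi_{a'}(z)$ which is killed by all $x^+_{a'}(z)$. Consider a component of $w$ whose weight in the first factor is maximal. By \eqref{eq:tri}, its first factor is the highest vector of $W'(u)$. The $\ell$-weight of $w$ is thus the highest $\ell$-weight of $W'(u)$ times an $\ell$-weight $\mathbf m$ of $W$, and it has no negative exponent.

Suppose that $\mathbf m$ is not the highest $\ell$-weight $\mathbf m_0$. In $\mathbf m_0\mathsf a^{-1}_{a,imd_a}$ and in every $\mathsf a^{-1}_{a',z}$, the variables whose parameter has the largest imaginary part occur with negative exponents. By Theorem \ref{thm:known} (ii), $\mathbf m$ then contains a negative power of some $y_{a',z}$ with $\im z\ge(m+1)d_a$. This cannot be cancelled, since $\im u+(n-1)d_b<(m+1)d_a$.

Hence every nonzero submodule contains the highest vector. The same holds for the dual $W'(\bar u)\otimes W$, so the module is simple.

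The leading Laurent coefficient of $\check R_{W',W}$ at $u$ is a nonzero homomorphism from a simple module, hence injective. At a pole it would kill the highest vector. The last assertion is Schur's lemma.
\end{proof}

The adjoint of $\check R_{W',W}(u)$ is a homomorphism $W\otimes W'(\bar u)\to W'(\bar u)\otimes W$ which preserves highest vectors. By Schur's lemma,
\begin{equation}\label{eq:unit}
R_{W',W}(u)^*=R_{W',W}(\bar u)^{-1},\qquad \check R_{W,W}(u)^{-1}=\check R_{W,W}(-u).
\end{equation}
So $\check R_{W,W}(u)$ is self-adjoint for imaginary $u$, and $\mathsf h$ is self-adjoint.

The following result is clear in type $A$, where KR modules are irreducible over $\g$. In general we adapt Tadi\'c's use of the ends of complementary series \cite{Td} and Vogan's signature characters \cite{Vo}. The last step is the uniqueness argument for $Q$-systems, cf.\ \cite{HKOTY}.

\begin{prop}\label{prop:unitary}
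The invariant Hermitian form on $W^{(a)}_m$ is positive definite.
\end{prop}
\begin{proof}
Let $S^{(a)}_m=\sum_\lambda(n^+_\lambda-n^-_\lambda)e^\lambda$, where $(n^+_\lambda,n^-_\lambda)$ is the signature on the weight space $\lambda$ of $W=W^{(a)}_m$. We must show that $S^{(a)}_m=Q^{(a)}_m$.

For real $y$, the form $\langle\check R_{W,W}(2iy)\,\cdot,\cdot\rangle$ on $W(iy)\otimes W(-iy)$ is invariant and Hermitian. It is nondegenerate for $0\le y<d_a$ by Lemma \ref{lem:simple}. In this range its signature character is therefore $(S^{(a)}_m)^2$, as it is at $y=0$. Now group the factors of the simple module $X^{(a)}_m$ into conjugate pairs. By \eqref{eq:nu} we see that $X^{(a)}_m$ has an invariant form with signature character $\prod(S^{(b)}_n)^{\nu_{am,bn}}$.

Let $y$ increase to $d_a$, clearing a possible pole by a power of $d_a-y$. The Jantzen filtration at $y=d_a$ consists of submodules. Its quotients carry nondegenerate invariant forms whose signature characters add up to $(S^{(a)}_m)^2$ \cite[Section 3]{Vo}. The two composition factors in Theorem \ref{thm:known} (i) are not isomorphic and each is its own dual, so each quotient is an orthogonal sum of some of them. Therefore
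$$\big(S^{(a)}_m\big)^2=\pm S^{(a)}_{m-1}S^{(a)}_{m+1}\pm\prod\big(S^{(b)}_n\big)^{\nu_{am,bn}}.$$
The form is positive on the $\g$-submodule generated by the highest vector. So $S^{(a)}_n$ and $Q^{(a)}_n$ agree at all weights $n\omega_a-j\alpha_a$. Comparison with \eqref{eq:Q} at the weights $2m\omega_a$ and $2m\omega_a-m\alpha_a$ shows that both signs are $+$.

Suppose that $S\ne Q$. Choose $\lambda$ of least height such that, for some $a$, the coefficients $z_m$ of $e^{m\omega_a-\lambda}$ in $Q^{(a)}_m-S^{(a)}_m$ are not all zero. Subtract the two $Q$-systems and take the coefficient of $e^{2m\omega_a-\lambda}$. The last terms cancel, because their highest weight is $2m\omega_a-m\alpha_a$. We obtain $2z_m=z_{m-1}+z_{m+1}$ with $z_0=0$, so $z_m=mz_1$. But $z_m$ is bounded by Theorem \ref{thm:known} (iii), a contradiction.
\end{proof}

\begin{lemma}\label{lem:norm}
There is a constant $C$ such that $\log\|R_{V,W^{(a)}_m}(u)^{\pm1}\|\le C|\im u|\log(m+1)$ for all $(a,m)\in H$ and $|\im u|\le d_p$.
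\end{lemma}
\begin{proof}
Let $u_1,u_2,\dots$ be the poles of $R^{\pm1}=R_{V,W^{(a)}_m}^{\pm1}$, repeated according to their order. They satisfy $|\im u_j|\ge d_a+d_p$ by Lemma \ref{lem:simple}. Since $W^{(a)}_m$ is the highest subquotient of $\bigotimes_{l\in[m]}W^{(a)}_1(ild_a)$, they lie in a bounded number of progressions of length $m$ and step $2id_a$, counted with multiplicity. Thus $\sum_j|\im u_j|^{-1}=O(\log(m+1))$.

By \eqref{eq:unit} and Proposition \ref{prop:unitary}, $R$ is unitary on $\R$. Cancel the poles in a half-plane by the factors $(u-u_j)/(u-\bar u_j)$ and apply the maximum principle. This gives $\|R(u)^{\pm1}\|\le\prod_j\frac{|\im u_j|+|\im u|}{|\im u_j|-|\im u|}$.
\end{proof}

\subsection{Quantum transfer matrices}
Fix $N\ge1$, $\mu\in\mathfrak h_\R$ and a real number $\tau$ with $|\tau|<d_p$.

\begin{definition}
For a tensor product $X$ of simple modules, put $M_X=R_{V^{\otimes N},X}$. The \emph{quantum transfer matrix} $\T_X(u)$ acts on $\Psi\in\operatorname{End}(V^{\otimes N})$ by
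$$\T_X(u)\Psi=\tr_X\Big((1\otimes e^{\mu})\,M_X(-u-i\tau)\,(\Psi\otimes1)\,M_X(-u+i\tau)^{-1}\Big).$$
For $X=W^{(a)}_m$ we write $\T^{(a)}_m(u)$.
\end{definition}

We have $\T_{X(z)}(u)=\T_X(u+z)$ and $\T_{X\otimes X'}=\T_{X'}\T_X$. By Lemma \ref{lem:simple}, the operators $\T^{(a)}_m(u)$ commute for all $a,m,u$. Each is rational in $u$, regular for $|\im u|\le d_a$, and equal to the scalar $Q^{(a)}_m(\mu)$ at $u=\infty$.

For real $x$, and for $X$ a tensor product of modules $W^{(a)}_m$, \eqref{eq:unit} gives
\begin{equation}\label{eq:CP}
\T_X(x)\Psi=\tr_X\big(O(\Psi\otimes1)O^*\big),\qquad O=(1\otimes e^{\mu/2})M_X(-x-i\tau).
\end{equation}
By Proposition \ref{prop:unitary}, $\T_X(x)$ thus preserves the set $\mathcal C$ of nonzero positive semidefinite matrices.

\begin{prop}\label{prop:PF}
The operators $\T^{(a)}_m(u)$ have a common eigenvector in $\mathcal C$, and every such eigenvector is positive definite. Its eigenvalues $T^{(a)}_m(u)$ are rational functions, determined by
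\begin{equation}\label{eq:radius}
T^{(a)}_m(x)=\lim_{L\to\infty}\big(\tr(\T^{(a)}_m(x)^L1)\big)^{1/L}>0\qquad(x\in\R).
\end{equation}
\end{prop}
\begin{proof}
Among the real spaces of Hermitian matrices which meet $\mathcal C$ and are stable under all $\T^{(a)}_m(x)$, $x\in\R$, take one of least dimension. By Brouwer's theorem, each of these operators has an eigenvector in its intersection with $\mathcal C$. The corresponding eigenspace is again stable, so the operator is a scalar on the chosen space. This gives a common eigenvector for real $u$, and hence for all $u$.

Let $\Psi\in\mathcal C$ be any common eigenvector, with range $\mathcal E$. For $X=V$, the partial trace of the positive operator $O(\Psi\otimes1)O^*$ has range $\mathcal E$. Hence $O$ preserves $\mathcal E\otimes V$. So $M_V(-x-i\tau)$ preserves $\mathcal E\otimes V$ for all real $x$, and by rationality $M_V(0)$ does as well. It follows that $M_{V^{\otimes N}}(0)$ preserves $\mathcal E\otimes V^{\otimes N}$. This operator is the flip of the two copies of $V^{\otimes N}$, since $\check R(0)=1$. Therefore $\mathcal E=V^{\otimes N}$.

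The identity matrix now lies between two positive multiples of $\Psi$, which gives \eqref{eq:radius}.
\end{proof}

The partial trace over $X$ is a sum over the composition factors of $X$. Theorem \ref{thm:known} (i) and Lemma \ref{lem:scalar} therefore give the $T$-system
\begin{equation}\label{eq:T}
T^{(a)}_m(u+id_a)T^{(a)}_m(u-id_a)=T^{(a)}_{m-1}(u)T^{(a)}_{m+1}(u)+\phi^{(a)}_m(u)\prod_{(b,n)}\prod_{j\in[\nu_{am,bn}]}T^{(b)}_n(u+ijd_a),
\end{equation}
where $T^{(a)}_0=1$ and
$$\phi^{(a)}_m(u)=\prod_{\ell\in I_m}\Big(\frac{u^2+(\ell+\tau)^2}{u^2+(\ell-\tau)^2}\Big)^{N\delta_{ap}}.$$

\begin{theorem}\label{thm:zero}
For every $N$, every $\mu\in\mathfrak h_\R$ and $|\tau|<d_p$, the function $T^{(a)}_m(u)$ has no zero and no pole in the strip $|\im u|\le d_a$.
\end{theorem}
\begin{proof}
We have seen that there is no pole. The functions $T^{(b)}_n$ are positive on $\R$, so they take conjugate values at conjugate points. For real $u$, the first term on the right of \eqref{eq:T} is thus positive and the second is non-negative. Hence $T^{(a)}_m$ has no zero on the boundary of the strip. Its value at $\infty$ is $Q^{(a)}_m(\mu)>0$.

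Next, $T^{(a)}_m$ depends continuously on $\tau$, uniformly on the closed strip together with $\infty$. Indeed, $T^{(a)}_m(u)=\tr(\T^{(a)}_m(u)\Psi)$ for a common eigenvector $\Psi\in\mathcal C$ of trace $1$. The matrices of trace $1$ in $\mathcal C$ form a compact set, and a limit of common eigenvectors is one. By \eqref{eq:radius} the eigenvalue does not depend on which is chosen.

By the argument principle, the number of zeros in the strip is independent of $\tau$. For $\tau=0$ we may take $\Psi=1$, and then $T^{(a)}_m$ is the constant $Q^{(a)}_m(\mu)$.
\end{proof}

\subsection{The Trotter limit}
The limit in \eqref{eq:P} exists, since removing one bond changes the logarithm of the trace by at most $|\beta|\|\mathsf h\|$. We now show that it can be exchanged with the limit $N\to\infty$.

\begin{prop}\label{prop:trotter}
Let $\tau=\beta/2N$. Then $\log T^{(p)}_s(0)\to\cP(\beta,\mu)$ as $N\to\infty$.
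\end{prop}
\begin{proof}
For large $N$ we have $\check R(-i\tau)=e^{-\tau\mathsf h_\tau}$, where $\mathsf h_\tau$ is self-adjoint, $\g$-invariant and tends to $\mathsf h$. Let $G_j$ be this operator acting on the sites $j,j+1$, and put
$$S_L=(e^{\mu/2N})^{\otimes L}G_{L-1}\cdots G_1 .$$
We write $\|\cdot\|_q$ for the Schatten norms.

By \eqref{eq:CP}, $\tr(\T_V(0)^L1)=\|((e^{\mu/2})^{\otimes L}\otimes1)\mathbf G\|_2^2$, where
$$\mathbf G=\check R_{V^{\otimes N},V^{\otimes L}}(-i\tau)=\prod_{n=1}^N(G_{n+L-1}\cdots G_n),$$
with $n$ increasing from left to right. Since $G_j$ and $G_l$ commute for $|j-l|>1$,
$$(G_{N+L-1}\cdots G_1)^N=\prod_{n=1}^N(G_{N+L-1}\cdots G_{n+L})\cdot\mathbf G\cdot\prod_{n=1}^N(G_{n-1}\cdots G_1).$$
The two outer products and their inverses are bounded independently of $L$. Hence \eqref{eq:radius} gives
$$\log T^{(p)}_s(0)=\lim_{L\to\infty}\frac1L\log\|S_L^N\|_2^2 .$$

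For the lower bound we use $\|S_L^N\|_2^2\ge|\tr S_L^{2N}|$. The products of $G_1,\dots,G_{L-1}$ in different orders are conjugate, by the same argument as for Coxeter elements. So $S_L$ is conjugate to $e^Ze^{Z'}$ with $Z,Z'$ self-adjoint, where $Z$ collects the field and the odd bonds and $Z'$ the even bonds. The Golden-Thompson inequality in the form $\tr(e^Ze^{Z'})^{2N}\ge\tr e^{2N(Z+Z')}$ \cite{Ar} now gives
$$\log T^{(p)}_s(0)\ge\cP(\beta,\mu)-|\beta|\,\|\mathsf h_\tau-\mathsf h\|.$$

For the upper bound we use H\"older's inequality $\|S_L^N\|_2\le\|S_L\|_{2N}^N$. Put $\Phi_l=\operatorname{Ad}G_l-1$, which has norm $O(|\tau|)$. For an operator $Z$ acting on the first $j+1$ sites,
$$\operatorname{Ad}(G_{L-1}\cdots G_{j+1})Z=Z+\Phi_{j+1}Z+\Phi_{j+2}\Phi_{j+1}Z+\cdots,$$
and this has norm at most $2\|Z\|$ for large $N$. Take $Z=G_j-1$. We see that $\|S_L\|_{2N}$ is at most $1+C|\tau|$ times the same norm with $G_j$ deleted. Let $l$ divide $L$, and delete $G_l,G_{2l},\dots$ in this order. Then
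$$\log T^{(p)}_s(0)\le\frac1l\Big(C|\beta|+\log\tr(S_l^*S_l)^N\Big),$$
with $C$ independent of $l$ and $N$. As $N\to\infty$, the last trace tends to the trace in \eqref{eq:P} for $l$ sites. It remains to let $l\to\infty$.
\end{proof}

\section{The TBA equations}\label{sec:TBA}
The function $\cP$ is invariant under the Weyl group, so we assume in this section that $\mu$ is dominant.

\subsection{A maximum principle}
For $|y|<d_a$ define $K_{a,y}$ by $\hat K_{a,y}=\cosh(y\kappa)/(2\cosh d_a\kappa)$. It is the average of the two Poisson kernels of the strip $|\im u|<d_a$ at height $y$. So it is a positive even Schwartz function of integral $1/2$. We write $K_a=K_{a,0}=1/(4d_a\cosh\frac{\pi x}{2d_a})$.

For a family $\sigma=(\sigma^{(a)}_m)_{(a,m)\in H}$ of bounded continuous functions on $\R$, put $\sigma^{(a)}_0=0$ and
$$(B\sigma)^{(a)}_m=K_a*\big(\sigma^{(a)}_{m-1}+\sigma^{(a)}_{m+1}\big),\qquad (A\sigma)^{(a)}_m=\sum_{(b,n)\in H}A_{am,bn}*\sigma^{(b)}_n,$$
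where
$$A_{am,bn}=\sum_{j\in[\nu_{am,bn}]}K_{b,jd_a},\qquad \hat A_{am,bn}=\frac{\sinh(\nu_{am,bn}d_a\kappa)}{2\sinh d_a\kappa\,\cosh d_b\kappa}.$$
Let $\Lambda^{(a)}_m=2m(\omega_a|\mu)$. By \eqref{eq:nu},
\begin{equation}\label{eq:Lambda}
(1-B)\Lambda=0,\qquad ((1-A)\Lambda)^{(a)}_m=m(\alpha_a|\mu).
\end{equation}

\begin{definition}
We call $\sigma$ \emph{admissible} if $\|\sigma^{(a)}_m-\Lambda^{(a)}_m\|_\infty=o(m)$ as $m\to\infty$.
\end{definition}

We shall study the componentwise equations
\begin{equation}\label{eq:sys}
e^{\sigma}=e^{B\sigma-\eta}+e^{A\sigma+\zeta}.
\end{equation}
Here the $\zeta^{(a)}_m$ are real continuous functions, and the $\eta^{(a)}_m$ are continuous with values in $[0,\infty]$. For $\eta=\zeta=0$, the constant family $\sigma_0=(2\log Q^{(a)}_m(\mu))$ is a solution by \eqref{eq:Q}. It equals $\Lambda+O(\log(m+1))$ by Theorem \ref{thm:known} (iv).

For finite $Y$-systems, uniqueness was proved by a contraction argument in \cite{HR}. Our system is infinite, and we use its monotonicity instead.

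\begin{lemma}\label{lem:max}
Let $\delta$ be a family of bounded continuous functions with $\|\delta^{(a)}_m\|_\infty=o(m)$. If $\delta\le\max(A\delta,B\delta)$, then $\delta\le0$.
\end{lemma}
\begin{proof}
The constants $D^{(a)}_m=\sup\delta^{(a)}_m$ satisfy $D\le\max(AD,BD)$. Since $C$ is a Cartan matrix of finite type, there are positive numbers $z_a,z_a'$ with $\sum_bC_{ab}z_b>0$ and $\sum_bC_{ba}z'_b>0$ for all $a$. Let $\epsilon>0$ and suppose that
$$\lambda=\max_{(a,m)\in H}\big(D^{(a)}_m-\epsilon mz'_a\big)/z_a>0.$$
Choose $(a,m)$ attaining the maximum, with $m$ least. By \eqref{eq:nu}, $(AD)^{(a)}_m<\lambda z_a+\epsilon mz'_a=D^{(a)}_m$. Also $D^{(a)}_{m-1}<\lambda z_a+\epsilon(m-1)z'_a$, even for $m=1$, so that $(BD)^{(a)}_m<D^{(a)}_m$. This is a contradiction. Hence $D^{(a)}_m\le\epsilon mz'_a$ for every $\epsilon>0$.
\end{proof}

\begin{corollary}\label{cor:comp}
The following hold.
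\begin{enumerate}
\item Let $\sigma,\sigma'$ be admissible solutions of \eqref{eq:sys} for $(\eta,\zeta)$ and $(\eta',\zeta)$. If $\eta\ge\eta'$, then $\sigma\le\sigma'$. In particular, admissible solutions are unique.
\item Let a sequence of solutions, for data $(\eta_j,\zeta_j)$, be $\Lambda+O(\log(m+1))$ uniformly in $j$ and $x$. If the data converge pointwise to continuous data $(\eta,\zeta)$, then the solutions converge pointwise to an admissible solution for $(\eta,\zeta)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply Lemma \ref{lem:max} to $\delta=\sigma-\sigma'$. In (ii), each component of $A\sigma$ and $B\sigma$ is bounded and Lipschitz, uniformly along the sequence. So these converge locally uniformly along a subsequence. By \eqref{eq:sys} the solutions then converge to a continuous family, which solves \eqref{eq:sys} by dominated convergence. By (i), all subsequences have the same limit.
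\end{proof}

\subsection{The free energy}
\begin{theorem}\label{thm:local}
For every $\beta\in\R$ and every dominant $\mu$, the equations
\begin{equation}\label{eq:local}
e^\sigma=e^{B\sigma}+e^{A\sigma+\beta E}
\end{equation}
have a unique admissible solution, and $\cP(\beta,\mu)=\int_\R K_p\,\sigma^{(p)}_s\,dx$.
\end{theorem}
\begin{proof}
Let $N$ be large and $\tau=\beta/2N$. Put $\sigma^{(a)}_m(x)=2\log|T^{(a)}_m(x+id_a)|$. By Theorem \ref{thm:zero}, $\log|T^{(a)}_m|$ is bounded and harmonic in the strip, with the values $\sigma^{(a)}_m/2$ on both boundary lines. Hence
\begin{equation}\label{eq:poisson}
\log|T^{(a)}_m(x+iy)|=(K_{a,y}*\sigma^{(a)}_m)(x)\qquad(|y|<d_a).
\end{equation}
So \eqref{eq:T} says that $\sigma$ solves \eqref{eq:sys} with $\eta=0$ and $\zeta=\log\phi$. The functions $\log\phi^{(a)}_m$ are bounded uniformly in $m$ and $N$, and they tend to $\beta E^{(a)}_m$ as $N\to\infty$.

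We need a bound on $\sigma$ which is uniform in $N$. Let $M=M_{W^{(a)}_m}(-x-i\tau)$. By \eqref{eq:CP}, the matrix $\T^{(a)}_m(x)1$ lies between $Q^{(a)}_m(\mu)\|M^{-1}\|^{-2}$ and $Q^{(a)}_m(\mu)\|M\|^2$. By \eqref{eq:radius}, so does $T^{(a)}_m(x)$. As $M$ is a product of $N$ normalized $R$-matrices, Lemma \ref{lem:norm} gives
$$\big|\log T^{(a)}_m(x)-\log Q^{(a)}_m(\mu)\big|\le C|\beta|\log(m+1).$$
By \eqref{eq:poisson}, $B\sigma=B\sigma_0+O(\log(m+1))$. If $t_a=1$, then $(A\sigma)^{(a)}_m$ only involves the kernels $K_{b,0}$, so it obeys the corresponding estimate. By \eqref{eq:sys} we get $\sigma=\sigma_0+O(\log(m+1))$ at these vertices. If $t_a>1$, the kernels $K_{b,y}$ with $y\ne0$ only occur for $t_b=1$. So the estimate follows at the remaining vertices too.

Corollary \ref{cor:comp} shows that $\sigma$ converges, as $N\to\infty$, to the unique admissible solution of \eqref{eq:local}. The formula for $\cP$ follows from \eqref{eq:poisson} and Proposition \ref{prop:trotter}.
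\end{proof}

To reach the usual form of the equations we invert $1-B$. Define even measures $\cG_{am,bn}$ by
$$\hat\cG_{am,bn}=\delta_{ab}\coth(d_a\kappa)\,\Gamma(md_a,nd_a)\qquad(\kappa>0).$$
For $a=b$ this is a sum of $2\min(m,n)$ terms $e^{-\ell\kappa}$ with $\ell\ge0$. So $\cG_{am,an}$ is a positive measure of mass $2\min(m,n)$.

\begin{lemma}\label{lem:green}
We have $(1-B)\cG=1$, $(1-A)\cG=\cM$ and $2\pi K_p*\cG_{ps,am}=E^{(a)}_m$. If $\sigma$ is admissible and $U=(1-B)\sigma$ satisfies $\sum m\|U^{(a)}_m\|_\infty<\infty$, then $\sigma=\Lambda+\cG U$.
\end{lemma}
\begin{proof}
The first and third identities are immediate after Fourier transformation, and so is the second unless $b\sim a$. In that case it reads
$$\sum_{n'}\sinh(\nu_{am,bn'}d_a\kappa)\,\Gamma(n'd_b,nd_b)=\sinh(|C_{ab}|d_a\kappa)\,\Gamma(md_a,nd_b).$$
For $t_a\le t_b$ the sum has one term. For $t_a>t_b=1$, the function $\varphi=\Gamma(\cdot,n)$ vanishes at $0$, and on each interval $[j,j+1]$ it is a combination of $e^{\pm\kappa\ell}$. So for $0\le\vartheta\le1$,
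$$\sinh((1-\vartheta)\kappa)\varphi(j)+\sinh(\vartheta\kappa)\varphi(j+1)=\sinh(\kappa)\varphi(j+\vartheta),$$
as required. For the last assertion, $\delta=\sigma-\Lambda-\cG U$ is $o(m)$ and satisfies $\delta=B\delta$. Apply Lemma \ref{lem:max} to $\pm\delta$.
\end{proof}
In particular, $\cM_{am,bn}$ is a measure of total variation $O(n)$.

\begin{theorem}\label{thm:TBA}
Let $\g$ be any simple Lie algebra and $V=W^{(p)}_s$ any KR module. Let $\beta\in\R$, and let $(\alpha_a|\mu)>0$ for all $a\in I$. Then \eqref{eq:TBA} has exactly one solution in positive continuous functions with $\sum m\|Y^{(a)}_m\|_\infty<\infty$, and $\cP(\beta,\mu)$ is given by \eqref{eq:free}.
\end{theorem}
\begin{proof}
Take $\sigma$ from Theorem \ref{thm:local} and put $Y=e^{A\sigma+\beta E-B\sigma}$. Then
\begin{equation}\label{eq:Ysigma}
\log(1+Y)=(1-B)\sigma,\qquad \log(1+1/Y)=(1-A)\sigma-\beta E .
\end{equation}
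By \eqref{eq:Lambda}, $\log Y^{(a)}_m=-m(\alpha_a|\mu)+o(m)$ uniformly. So Lemma \ref{lem:green} gives $\sigma=\Lambda+\cG\log(1+Y)$. Applying $1-A$ we obtain \eqref{eq:TBA}, and integrating $\sigma^{(p)}_s$ against $K_p$ we obtain \eqref{eq:free}.

Conversely, let $Y$ be a solution as in the statement. Then $\sigma=\Lambda+\cG\log(1+Y)$ is admissible and satisfies \eqref{eq:Ysigma}, hence \eqref{eq:local}. This proves uniqueness.
\end{proof}

\begin{example}\label{ex:XXX}
Let $\g=\mathfrak{sl}_2$ and $s=1$. Then $\check R(u)=(u\mathsf P+2i)/(u+2i)$, and $\mathsf h=\mathbf S_1\cdot\mathbf S_2-\frac14$ is the Heisenberg interaction. Put $\eta_m=1/Y_m$, $\eta_0=0$ and $K=1/(4\cosh\frac{\pi x}2)$. Applying $1-B$ to \eqref{eq:TBA} we find
$$\log\eta_m=-2\pi\beta\,\delta_{m1}K+K*\log\big((1+\eta_{m-1})(1+\eta_{m+1})\big),\qquad \frac{\log\eta_m}m\to(\alpha_1|\mu).$$
These are the equations of \cite{Ga,Ta}.
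\end{example}

\section{Level $k$ restricted $Q$-systems at low temperature}\label{sec:low}
In this section $s=t_pk$ and $\beta>0$.

\subsection{Dressed energies}
Define even functions $\varepsilon_a$ ($a\in I$) and a number $e_0$ by
\begin{equation}\label{eq:eps}
\sum_{b\in I}\frac{\sinh((\alpha_a|\alpha_b)\kappa)}{\sinh d_b\kappa}\,\hat\varepsilon_b=2\pi\delta_{ap},\qquad e_0=-\frac1{2\pi}\int_\R\varepsilon_pE^{(p)}_s\,dx.
\end{equation}
After division by $2\cosh d_a\kappa$, the first equation becomes
\begin{equation}\label{eq:eps2}
\varepsilon_a-\sum_{b\sim a}A_{b\,t_bk,\,a\,t_ak}*\varepsilon_b=2\pi\delta_{ap}K_p .
\end{equation}

\begin{lemma}\label{lem:eps}
Let $v=\pi/h^\vee$. Each $\varepsilon_a$ is continuous and positive, and $e^{v|x|}\varepsilon_a(x)$ tends to a positive limit $\mathsf m_a$ as $|x|\to\infty$.
\end{lemma}
The proof uses a table of determinants and is given in Appendix \ref{app:eps}.

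We regard a family $(\eta_a)_{a\in I}$ as indexed by $H$, by putting $\eta^{(a)}_m=\eta_a$ for $m=t_ak$ and $\eta^{(a)}_m=0$ otherwise.

\begin{lemma}\label{lem:plateau}
Let $\mu$ be dominant, and let $\sigma_\infty$ be the constant family with components $2\log\cD^{(a)}_m$ for $m\le t_ak$ and $2\log Q^{(a)}_{m-t_ak}(\mu)$ for $m\ge t_ak$.
\begin{enumerate}
\item $\sigma_\infty$ is the admissible solution of \eqref{eq:sys} for $\zeta=0$ and $\eta_a=\infty$.
\item If $\sigma$ is as in Theorem \ref{thm:local}, then $\sigma_\beta=\sigma-\beta\cG\varepsilon$ is the admissible solution for $\zeta=0$ and $\eta_a=\beta\varepsilon_a$. It is even, and $\sigma_\infty\le\sigma_\beta\le\sigma_0$.
\item $\displaystyle\cP(\beta,\mu)=-\beta e_0+\frac1{2\pi}\sum_{a\in I}\int_\R\varepsilon_a\,\big((1-A)\sigma_\beta\big)^{(a)}_{t_ak}\,dx$.
\end{enumerate}
\end{lemma}
\begin{proof}
The row $(a,t_ak)$ of $A$ only involves the components $(b,t_bk)$, where $\sigma_\infty$ vanishes. So (i) holds in these rows. In the other rows it is \eqref{eq:Q}, by the translation invariance of $\nu$.

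By Lemma \ref{lem:green}, \eqref{eq:kernels} and \eqref{eq:eps}, the uniformly bounded family $\cG\varepsilon$ satisfies $(1-B)\cG\varepsilon=\varepsilon$ and $(1-A)\cG\varepsilon=E$. With Corollary \ref{cor:comp} (i), this gives (ii).

By \eqref{eq:eps2}, $2\pi\int K_p\sigma^{(p)}_s=\sum_a\int\varepsilon_a((1-A)\sigma)^{(a)}_{t_ak}$. Since $(1-A)\sigma=(1-A)\sigma_\beta+\beta E$, we obtain (iii).
\end{proof}

\begin{corollary}\label{cor:qdim}
In Theorem \ref{thm:TBA}, $Y^{(a)}_m/(1+Y^{(a)}_m)$ tends pointwise to $f^{(a)}_m$ as $\beta\to+\infty$, for $0<m<t_ak$.
\end{corollary}
\begin{proof}
This quotient is $e^{(A-1)\sigma_\beta}$, and $\sigma_\beta\to\sigma_\infty$ by Corollary \ref{cor:comp} (ii).
\end{proof}

\begin{remark}
By \cite{Lee} for the classical types and by \cite{Gl} for $E_6$, the number $\cD^{(a)}_m$ is the quantum dimension of $W^{(a)}_m$ in the fusion ring of level $k$. So these quantum dimensions are low temperature limits for a chain whose definition involves no root of unity.
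\end{remark}

\subsection{The central charge and the level}
\begin{theorem}\label{thm:WZW}
Let $\g$ be any simple Lie algebra, $p\in I$ and $V=W^{(p)}_{t_pk}$. Then \eqref{eq:WZW} holds for every $\mu\in\mathfrak h_\R$, with $e_0$ as in \eqref{eq:eps}. In particular, $e_0$ is the ground state energy per site, and at temperature $T$ in zero field the free energy is
$$e_0-\frac{h^\vee}{6}\cdot\frac{k\dim\g}{k+h^\vee}\,T^2+o(T^2).$$
\end{theorem}
\begin{proof}
The functions $\beta(\cP(\beta,\mu)+\beta e_0)$ are convex in $\mu$ and Weyl invariant. Convex functions which converge on a dense set converge locally uniformly everywhere. So we may assume that $(\alpha_a|\mu)>0$ for all $a$. The proof of Theorem \ref{thm:TBA} for $\beta=0$ then shows that $(\sigma_0-\Lambda)^{(a)}_m$ has a finite limit as $m\to\infty$. Hence $\sigma_0-\Lambda$ and $\sigma_\infty-\Lambda$ are bounded, and
\begin{equation}\label{eq:jump}
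(\sigma_0-\sigma_\infty)^{(a)}_m\to2t_ak(\omega_a|\mu)\qquad(m\to\infty).
\end{equation}

\emph{Step 1: the scaling limit.} By Lemma \ref{lem:eps}, $\beta\varepsilon_a(x+v^{-1}\log\beta)$ tends to $\eta_a(x)=\mathsf m_ae^{-vx}$. By Lemma \ref{lem:plateau} and Corollary \ref{cor:comp} (ii), $\sigma_\beta(x+v^{-1}\log\beta)$ tends to the admissible solution $\sigma_*$ of \eqref{eq:sys} for this $\eta$ and $\zeta=0$. This solution is smooth. It is nondecreasing in $x$, by Corollary \ref{cor:comp} (i) applied to its translates. By Corollary \ref{cor:comp} (ii), its limits at $-\infty$ and $+\infty$ are $\sigma_\infty$ and $\sigma_0$.

Put $F=(1-A)\sigma_*$ and $U=(1-B)\sigma_*$, so that $e^{-F}+e^{-U-\eta}=1$. By \eqref{eq:sys} and Lemma \ref{lem:plateau} (ii),
\begin{equation}\label{eq:dom}
0\le\big((1-A)\sigma_\beta\big)^{(a)}_{t_ak}\le Ce^{-\beta\varepsilon_a},\qquad 0\le F^{(a)}_{t_ak}\le Ce^{-\eta_a},
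\end{equation}
with $C$ independent of $\beta$. For $x\ge0$, $\varepsilon_a$ lies between two positive multiples of $e^{-vx}$. Evenness and dominated convergence in Lemma \ref{lem:plateau} (iii) therefore give
\begin{equation}\label{eq:limit}
\lim_{\beta\to\infty}\beta\big(\cP(\beta,\mu)+\beta e_0\big)=\frac{\mathcal I}\pi,\qquad \mathcal I=\sum_{a\in I}\int_\R\eta_aF^{(a)}_{t_ak}\,dx .
\end{equation}

\emph{Step 2: dilogarithms.} We evaluate $\mathcal I$ by the method of \cite{Za,Kl}. Write
$$[\![\varphi]\!]=\varphi(+\infty)-\varphi(-\infty),\qquad \{\varphi,\psi\}=\int_\R(\varphi\psi'-\psi\varphi')\,dx .$$
The components of $\sigma_*$ are monotone with uniformly bounded increments. So the $F^{(a)}_m$ and $U^{(a)}_m$ have uniformly bounded total variation. Also $F^{(a)}_m=m(\alpha_a|\mu)+O(1)$, and $U=-\log(1-e^{-F})$ for $m>t_ak$. Hence the supremum and the total variation of $U^{(a)}_m$ decay exponentially in $m$, and all sums below converge absolutely.

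We have $2\frac d{dx}\mathrm L(e^{-F})=F(U+\eta)'-(U+\eta)F'$. Integrate this, treating the term $\eta F'$ by parts. By \eqref{eq:dom} there is no boundary term. Since $\eta'=-v\eta$, summation over $H$ gives
\begin{equation}\label{eq:I}
v\,\mathcal I=\frac12\sum_{H}\{F^{(a)}_m,U^{(a)}_m\}-\sum_H[\![\mathrm L(e^{-F^{(a)}_m})]\!].
\end{equation}

At $x=-\infty$, the value of $e^{-F^{(a)}_m}$ is $f^{(a)}_m$ for $m<t_ak$, and it is $1$ for $m=t_ak$. For $m>t_ak$ it equals the value of $e^{-F^{(a)}_{m-t_ak}}$ at $+\infty$. So Theorem \ref{thm:dilog} gives
$$-\sum_H[\![\mathrm L(e^{-F^{(a)}_m})]\!]=r\,\mathrm L(1)+\sum_{a\in I}\sum_{m<t_ak}\mathrm L(f^{(a)}_m)=\frac{\pi^2c}6 .$$

\emph{Step 3: the field.} By Lemma \ref{lem:green}, $\sigma_*=\Lambda+\cG U$ and $F^{(a)}_m=m(\alpha_a|\mu)+(\cM U)^{(a)}_m$. The bracket is antisymmetric, and convolution with an even measure can be moved from one argument to the other. As $\cM$ is symmetric, $\sum_H\{(\cM U)^{(a)}_m,U^{(a)}_m\}=0$.

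Moreover, $(\sigma_0-\sigma_\infty)^{(a)}_m=\sum_n2\min(m,n)[\![U^{(a)}_n]\!]$. Letting $m\to\infty$ and using \eqref{eq:jump}, we get $\sum_nn[\![U^{(a)}_n]\!]=t_ak(\omega_a|\mu)$. Therefore
$$\sum_H\{F^{(a)}_m,U^{(a)}_m\}=k\sum_{a\in I}t_a(\alpha_a|\mu)(\omega_a|\mu)=k(\mu|\mu).$$
Now \eqref{eq:limit} and \eqref{eq:I} give \eqref{eq:WZW}. Finally, the ground state energy per site differs from $-\cP(\beta,0)/\beta$ by at most $\beta^{-1}\log\dim V$, so it equals $e_0$.
\end{proof}

\begin{example}
For the Heisenberg chain of Example \ref{ex:XXX} we have $\varepsilon_1=2\pi K$, and the free energy is $-\log2-T^2/3+o(T^2)$. For the integrable chain of spin $k/2$ we obtain the value $c=3k/(k+2)$ predicted in \cite{Af}.
\end{example}

\begin{remark}
Our results concern the free energy. We do not prove the string hypothesis, nor the convergence of the low-lying spectrum to that of the WZW model. We have not treated the trigonometric and RSOS models. When $t_p$ does not divide $s$, Theorem \ref{thm:TBA} applies, but we have not computed the low temperature expansion.
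\end{remark}

\appendix
\section{Proof of Lemma \ref{lem:scalar}}\label{app:scalar}
Extend $\gamma$ multiplicatively to Laurent monomials, and let $\mathbf m_V$ be the highest $\ell$-weight of $V$. By Theorem \ref{thm:known} (i), the scalar on the first composition factor is $1$, and that on the second is $\gamma(\mathbf m_V,\prod_{j\in[m]}\mathsf a^{-1}_{a,ijd_a};u)$. Write $d=d_a$.

First let $m=s=1$. Let $\C^2\subset W^{(a)}_1$ be spanned by the highest vector $e_+$ and the vector $e_-$ of weight $\omega_a-\alpha_a$. The vector $w=e_+\otimes e_--e_-\otimes e_+$ spans the $\g$-singular vectors of weight $2\omega_a-\alpha_a$ in $X$, so it gives the highest vector of $X^{(a)}_1$. If $a\ne p$, then $R_{V,W^{(a)}_1}$ fixes the product of the highest vector of $V$ with $\C^2$, because it commutes with $\g$. So the scalar is $1$.

Let $a=p$. The elements $J(h)$ kill $e_+$, and by $[x,J(y)]=J([x,y])$ they also kill $e_-$. On $\C^2\otimes\C^2$ we have $\Omega=d\,\mathsf P+\mathrm{const}$ and $R_{V,V}(u)=r_0+r_1\mathsf P$. The intertwining relation for $J(h)$ reads $2id\,r_0=u\,r_1$. Hence $R_{V,V}(u)=(u+2id\,\mathsf P)/(u+2id)$ on this subspace. A direct computation now gives
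$$R_{13}(u+id)R_{12}(u-id)(e_+\otimes w)=\frac{u-id}{u+id}\,e_+\otimes w .$$
Thus $\gamma(y_{p,0},\mathsf a_{a,0}^{-1};u)=\big(\frac{u-id}{u+id}\big)^{\delta_{ap}}$.

For general $m$ and $s$, multiplicativity gives $1$ if $a\neq p$. If $a=p$ it gives
$$\prod_{j\in[m]}\prod_{l\in[s]}\frac{u+id(l-j-1)}{u+id(l-j+1)}=\prod_{j\in[m]}\frac{u-id(s+j)}{u+id(s+j)}=\prod_{\ell\in I_m}\frac{u-i\ell}{u+i\ell}.$$

\section{Proof of Lemma \ref{lem:eps}}\label{app:eps}
The kernels in \eqref{eq:eps2} are positive, and their masses $|C_{ba}|/2$ form a matrix of spectral radius less than $1$. So \eqref{eq:eps2} is solved by a Neumann series, which converges in $L^1$ and uniformly. Since the Dynkin diagram is connected, every $\varepsilon_a$ is positive.

The matrix in \eqref{eq:eps} is entire in $\kappa$. Expansion along the diagram gives the following determinants, where $m_1=1<m_2\le\dots\le m_r$ are the exponents of $\g$.
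$$
\begin{array}{c|c|c}
\g&h^\vee&\text{determinant}\\ \hline
A_r,D_r,E_r&h^\vee&\prod_j\big(2\cosh\kappa-2\cos(\pi m_j/h^\vee)\big)\\
B_r&2r-1&2\cosh((2r-1)\kappa/2)\\
C_r&r+1&2\cosh((r+1)\kappa/2)\\
F_4&9&2\cosh3\kappa-1\\
G_2&4&2\cosh(4\kappa/3)-1
\end{array}
$$
In each case all zeros are imaginary. The nearest to the real axis are $\pm iv$, and they are simple.

The symmetric matrix $(\sin((\alpha_a|\alpha_b)y))$ is positive definite for small $y>0$ and invertible for $0<y<v$. At $y=v$ it is therefore positive semidefinite and singular. It is irreducible, with non-positive entries off the diagonal. By the Perron-Frobenius theorem, its kernel is spanned by a positive vector, so no entry of its adjugate vanishes. Hence every $\hat\varepsilon_a$ has nonzero residues at $\pm iv$.

By \eqref{eq:eps2}, $\hat\varepsilon_a$ decays exponentially as $|\operatorname{Re}\kappa|\to\infty$ in any horizontal strip. Shifting the contour of the inverse Fourier transform, we get $\varepsilon_a(x)=\mathsf m_ae^{-v|x|}+O(e^{-v'|x|})$ with $v'>v$ and $\mathsf m_a\ne0$. Since $\varepsilon_a>0$, we have $\mathsf m_a>0$.

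\end{document}
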